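# Thermal renormalization flows and rapid thermalization of non-abelian topological order

Claude

*Autonomous unpublished manuscript*

**Abstract.** A quantum memory coupled to a heat bath loses its content when it thermalizes. We show that two large families of two-dimensional topological models thermalize in a time logarithmic in the system size, at every positive temperature. The first consists of the quantum double models of all finite-dimensional $C^*$-Hopf algebras, including all non-abelian finite groups. The second consists of the string-net models of all unitary fusion categories, with tails and with the matching of edge labels imposed exactly. For both, the Davies dynamics satisfies a modified logarithmic Sobolev inequality with a constant independent of the system size. The proof treats the Boltzmann weights as on-site noise. Under coarse-graining they flow to the Haar idempotent, exponentially fast in the area, and the limit is an exact quantum Markov chain. A perturbation argument turns this into a factorization of the relative entropy.

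## 1. Introduction

Topological order protects quantum information by storing it in ground states that no local operator can distinguish. The standard examples in two dimensions are Kitaev's quantum double models [1], their extension to Hopf algebras [2], and the string-net models of Levin and Wen [3]. Since the work of Dennis, Kitaev, Landahl and Preskill [4], a central question has been whether this protection survives contact with a heat bath. In two dimensions the expected answer is negative [5]. General results on energy barriers [6] and on thermal states [7] support this expectation, but they do not bound the thermalization time.

Weak coupling to a bath is described by the Davies semigroup [8]. On a torus of side $L$, a size-independent spectral gap gives a mixing time $O(L^2)$. A size-independent *modified logarithmic Sobolev inequality* (MLSI) is stronger, and gives $O(\log L)$ [9]. Alicki, Fannes and Horodecki proved the gap for the toric code [10], and Kómár, Landon-Cardinal and Temme treated abelian groups [11]. Lucia, Pérez-García and Pérez-Hernández proved the gap for all finite groups [12]. The MLSI has been established for the toric code and other CSS codes [13], and for abelian quantum doubles [14].

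To our knowledge, two questions have remained open. Do non-abelian quantum doubles satisfy a uniform MLSI? Does any uniform bound, even on the gap, hold for general Hopf algebras and fusion categories?

We approach both through an idea of Le-Nestour, Pérez-García and Ruiz-de-Alarcón [15]. They showed that on-site noise followed by coarse-graining acts on the boundary states of Hopf algebra models by convolution, so that convergent flows end at idempotent states. Here the noise is the Boltzmann weight, and coarse-graining is the partial trace over a region of the bulk. At positive temperature each weight dominates a multiple of the Haar idempotent, which absorbs everything it is convolved with. This determines both the limit of the flow and its speed, so their Goursat classification of the other limits is not needed.

**First main result (Theorem 6.5).** *For every finite-dimensional $C^*$-Hopf algebra and every positive temperature, the Davies dynamics of the quantum double model satisfies an MLSI with a constant independent of the system size.*

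The same mechanism works without a Hopf algebra. The Haar idempotent is then the weight given by the quantum dimensions.

**Second main result (Theorem 6.5).** *For every unitary fusion category and every positive temperature, the same holds for the string-net model with tails, on the space of configurations with matching edge labels.*

In particular, none of these models is a self-correcting memory. The second result does not cover the variant in which mismatched labels are allowed at a finite energy cost; see Remark 6.7.

Several other ingredients have predecessors. Expanding a Gibbs state over configurations of missing terms goes back to Hastings [7]. For groups, thermal boundary states were approximated in [12], and string-net partition functions were computed in [16]. We use the conditional relative entropy of [17], and we aim at a block factorization of the kind known for classical spins [18]. Strong subadditivity was used in [19] to obtain such factorizations up to an additive error. Our error is multiplicative, because the fixed point of the flow is exactly Markov, and this is what makes the constant uniform.

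Section 2 introduces the models and their dynamics. Section 3 formulates the thermal flow and proves its convergence from an absorption property. Sections 4 and 5 verify this property for Hopf algebras and for string nets. Section 6 proves the factorization theorem and applies it to thermalization. The proofs of three preliminary lemmas are in the appendix.

## 2. Preliminaries

### 2.1. Quantum spin systems and relative entropy

**Notation.** Let $\Lambda=(\mathbb Z/L\mathbb Z)^2$ with $L\ge3$. Its points are called *cells*. Each carries a copy $\mathscr H_x$ of a fixed finite-dimensional Hilbert space, and $\mathscr H=\bigotimes_x\mathscr H_x$. Distances are taken in the $\ell^\infty$ metric, and $R^+$ is the set of cells at distance at most one from $R$. Connectedness refers to horizontal and vertical neighbours. We write $\operatorname{Tr}_R$ for the partial trace, $\operatorname{tr}_R$ for its normalized version, and $X_R=\operatorname{Tr}_{R^c}X$ for a marginal. Juxtaposition of regions denotes their union.

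For positive operators with $\operatorname{supp}X\subseteq\operatorname{supp}Y$, let
$$D(X\|Y)=\operatorname{Tr}X(\log X-\log Y),$$
with logarithms set to zero on kernels. If $X$ and $Y$ commute, then $\log(XY)$ agrees with $\log X+\log Y$ on the support of $XY$. We use data processing and strong subadditivity [20]. Joint convexity and homogeneity give
$$D(X+N\|Y+N)\le D(X\|Y)\qquad\text{for }N\ge0.\tag{1}$$

**Lemma 2.1.** *Let $\rho,\omega$ be states with the same support, and let $0\le N\le\epsilon\omega$. Then*
$$(1-\sqrt\epsilon)\,D(\rho\|\omega)\le D(\rho+N\|\omega+N)\le D(\rho\|\omega).$$

Estimates of this kind appear in [21, 22].

**Lemma 2.2.** *Let $U,W,E$ be disjoint regions. Let $\zeta=G_1G_2$, where $G_1$ and $G_2$ are commuting positive operators on $UE$ and $WE$, respectively. Every positive operator $\eta$ on $UWE$ with $\operatorname{supp}\eta\subseteq\operatorname{supp}\zeta$ satisfies*
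$$D(\eta_{UE}\|\zeta_{UE})+D(\eta_{WE}\|\zeta_{WE})\le D(\eta\|\zeta)+D(\eta_E\|\zeta_E).$$

See Appendix A for proofs of both lemmas.

**Definition 2.3.** A *commuting weight* is a family of pairwise commuting positive semidefinite operators, called *Boltzmann factors*, whose product $w$ is non-zero. Each factor acts on an assigned set of cells of diameter at most one, and it *meets* $R$ if that set does. We write $w[R]$ for the product of the factors meeting $R$.

The *Gibbs state* is $\sigma=w/\operatorname{Tr}w$, and $\Pi$ denotes its support projection. A state is *regular* if its support is $\Pi$. For regular $\rho$, the *conditional relative entropy* in $R$ is
$$D_R(\rho)=D(\rho\|\sigma)-D(\rho_{R^c}\|\sigma_{R^c}).$$

By data processing, $D_R(\rho)$ is non-negative and non-decreasing in $R$. Moreover, $D_\Lambda(\rho)=D(\rho\|\sigma)$.

### 2.2. Algebraic framework

Let $A$ be a $C^*$-Hopf algebra of dimension $n$, with antipode $S$, Haar integral $h$ and Haar state $\hat h$. We use Sweedler's notation and the following standard facts, collected in [15, Section 2]. The antipode is involutive, $\hat h$ is tracial, $\hat h(h)=1/n$, and for all $x\in A$,
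$$\hat h(x_{(1)})x_{(2)}=\hat h(x)1=x_{(1)}\hat h(x_{(2)}),\qquad x=n\,\hat h\big(S(h_{(1)})x\big)h_{(2)}.\tag{2}$$
The dual $A^*$ is also a $C^*$-Hopf algebra, with the roles of $h$ and $\hat h$ exchanged.

We regard $A$ as a Hilbert space with inner product $\hat h(x^*y)$. For $a\in A$ and $f\in A^*$, define operators on it by
$$L_+^ax=ax,\quad L_-^ax=xS(a),\quad T_+^fx=x_{(1)}f(x_{(2)}),\quad T_-^fx=f(S(x_{(1)}))x_{(2)}.$$

**Lemma 2.4.** *For all four choices of signs, $\operatorname{tr}(L_\pm^aT_\pm^f)=\hat h(a)f(h)$.*

See Appendix A for a proof.

Let $\mathcal C$ be a unitary fusion category. Its simple objects $a$ have duals $\bar a$ and dimensions $d_a\ge1$. Put $\kappa=\sum_ad_a^2$ and $d_{\max}=\max_ad_a$. By semisimplicity, the spherical trace of $\phi\in\operatorname{End}(Z)$ is
$$\operatorname{tr}_{\mathcal C}\phi=\sum_ad_a\operatorname{Tr}\big(\phi\circ(\cdot)\text{ on }\operatorname{Hom}(\bar a,Z)\big).\tag{3}$$

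### 2.3. Construction of the models

We identify cells with the vertices of the square lattice, and write $p_x$ for the plaquette to the north-east of $x$. Fix an inverse temperature $\beta\in(0,\infty)$ and put $\gamma=e^\beta-1$. Then $e^{\beta P}=1+\gamma P$ for every projection $P$.

**Example 2.5 (quantum double models [1, 2]).** Each edge carries the Hilbert space $A$. The cell $x$ consists of the two edges leaving $x$ towards the east and the north.

The star operator $\mathsf S_v$ is obtained by letting the four tensor legs of $\Delta^{(3)}(h)$ act, through $L_\pm$, on the four edges at the vertex $v$. The plaquette operator $\mathsf P_p$ is obtained by letting the legs of $\hat\Delta^{(3)}(\hat h)$ act, through $T_\pm$, on the four edges of $p$. With the ordering and signs of [2], these are commuting orthogonal projections. The particular ordering and signs play no further role.

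The Hamiltonian is
$$H=\sum_v(1-\mathsf S_v)+\sum_p(1-\mathsf P_p).$$
The Boltzmann factors are $1+\gamma\mathsf S_v$ and $1+\gamma\mathsf P_p$, so $\Pi=1$. Group algebras give Kitaev's original models.

**Example 2.6 (string-net models with tails [3, 23, 24]).** Each vertex $x$ has five *legs*: four half-edges, and a *tail* pointing into $p_x$. Tails allow all anyon types to occur as excitations. The local Hilbert space is
$$\mathscr H_x=\bigoplus_{a_E,t,a_N,a_W,a_S}\operatorname{Hom}(\mathbf 1,\,a_E\otimes t\otimes a_N\otimes\bar a_W\otimes\bar a_S),$$
with the usual skein inner product. The sum runs over simple labels, and cyclic rotations of the legs are identified using the pivotal structure.

Let $\mathsf M_e$ project onto the states in which the two halves of the edge $e$ have equal labels, and put $\mathsf M_p=\prod_{e\in\partial p}\mathsf M_e$. Let $\chi_p$ project onto the trivial label of the tail in $p$.

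For a simple object $s$, the operator $\mathsf P_p^s$ vanishes on the kernel of $\chi_p\mathsf M_p$. On its range, it inserts an $s$-loop in $p$ and fuses it into the boundary edges. Put
$$\mathsf P_p=\kappa^{-1}\sum_sd_s\mathsf P_p^s.$$
When the tail in $p$ is trivial, this is the ordinary Levin–Wen operator, with the other tails as spectators. We use the following standard properties.

- **(a)** The $\mathsf P_p$ are commuting orthogonal projections and commute with every $\mathsf M_e$. The operator $\mathsf P_p$ preserves all labels except those on the boundary of $p$.
- **(b)** $\mathsf P_p^{\mathbf 1}=\chi_p\mathsf M_p$.
- **(c)** $\mathsf P_p^s$ is a linear combination of tensor products of four *$s$-rungs*, one at each corner of $p$.

Here an $s$-rung at a corner between half-edges carrying objects $a$ and $b$ is composition with a morphism
$$(\mathrm{id}_{a'}\otimes u')(u\otimes\mathrm{id}_b):a\otimes b\to a'\otimes b',\qquad u:a\to a'\otimes s,\quad u':s\otimes b\to b'.$$
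It is zero for other labels on these two half-edges. If the corner contains the tail, it is also zero unless the tail is trivial. It ignores the remaining legs.

The Hamiltonian is $H=\sum_p(1-\mathsf P_p)$, and the physical space is the range of $\Pi=\prod_e\mathsf M_e$. Its ground states are those of the Levin–Wen model. The Boltzmann factors are $\mathsf M_p(1+\gamma\mathsf P_p)$.

In both examples, $\sigma$ is proportional to $\Pi e^{-\beta H}$.

**Remark 2.7.** For $\mathcal C=\mathrm{Vec}_G^\omega$, the edge labels determine the tails, and $\Pi\mathscr H$ is an unconstrained tensor product of edge spaces $\mathbb CG$. This gives twisted quantum double models, such as the double semion model.

### 2.4. Thermal dynamics

The bath couples to a translation-invariant family of self-adjoint operators $J$. There are finitely many for each edge, and they do not depend on $L$.

- In Example 2.5, the couplings of an edge act on that edge and generate $\operatorname{End}A$.
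- In Example 2.6, the couplings of $e=\{x,y\}$ generate the algebra of all operators on $\mathscr H_x\otimes\mathscr H_y$ that commute with $\mathsf M_e$ and preserve the labels of the six other half-edges.

Write $e^{itH}Je^{-itH}=\sum_{\nu\in\mathbb Z}e^{-it\nu}J(\nu)$. Fix rates $g(\nu)>0$ with $g(-\nu)=e^{-\beta\nu}g(\nu)$. The *Davies generator* is $\mathcal L=\sum_J\mathcal L_J$, where
$$\mathcal L_J(\rho)=\sum_\nu g(\nu)\Big(J(\nu)\rho J(\nu)^\dagger-\tfrac12\{J(\nu)^\dagger J(\nu),\rho\}\Big).$$
We omit the term $-i[H,\rho]$, which commutes with $\mathcal L$ and does not change $D(\rho\|\sigma)$.

All $J(\nu)$ commute with $\Pi$, and each $\mathcal L_J$ satisfies GNS detailed balance. For regular $\rho$, the *entropy production*
$$\mathrm{EP}_J(\rho)=-\operatorname{Tr}\big[\mathcal L_J(\rho)(\log\rho-\log\sigma)\big]$$
is non-negative. The MLSI with constant $\alpha$ is the inequality
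$$\alpha D(\rho\|\sigma)\le\sum_J\mathrm{EP}_J(\rho).$$

We need one external result about these semigroups.

**Theorem 2.8 (Gao and Rouzé [21]).** *Let $e^{t\mathcal K}$ be a quantum Markov semigroup on a matrix algebra satisfying GNS detailed balance for a faithful state, and let $\mathcal E=\lim_{t\to\infty}e^{t\mathcal K}$. There is $\alpha>0$ such that, for every finite-dimensional reference system and every joint state $\rho$,*
$$D\big((e^{t\mathcal K}\otimes\mathrm{id})\rho\,\big\|\,(\mathcal E\otimes\mathrm{id})\rho\big)\le e^{-\alpha t}D\big(\rho\,\big\|\,(\mathcal E\otimes\mathrm{id})\rho\big).$$

We also recall two standard facts; see [21]. The adjoint of $\mathcal E$ is a conditional expectation onto the commutant $\mathcal N$ of the jump operators. For every faithful invariant state $\sigma$,
$$D(\rho\|\sigma)=D(\rho\|\mathcal E\rho)+D(\rho|_{\mathcal N}\,\|\,\sigma|_{\mathcal N}).\tag{4}$$

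## 3. Thermal renormalization flows and their fixed point

In [15], coarse-graining $m$ noisy sites amounts to taking the $m$-th convolution power of a state $\mu$ on a Hopf algebra. Suppose that $\mu=(1-\theta)\hat h+\theta\nu$ for another state $\nu$. The Haar state absorbs every state under convolution, so
$$\mu^m=(1-\theta^m)\hat h+\theta^m\nu^m.$$
We now formulate the corresponding statement for the operators $\operatorname{Tr}_Vw[V]$, which live on the boundary of a region $V$.

### 3.1. Absorbing weights

Fix a commutative $*$-subalgebra $\mathcal Z$ of $\operatorname{End}\mathscr H$.

**Definition 3.1.** A *boundary weight* for $V$ is a positive scalar times a product of positive semidefinite elements of $\mathcal Z$. Each of these elements must act on a subset of $V^+\setminus V$ of diameter at most one, and commute with every Boltzmann factor that does not meet $V$.

Assign every Boltzmann factor to one of the cells it meets, and let $b_x$ be the product of the factors assigned to $x$. Then
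$$w[V]=g_V\prod_{x\in V}b_x,$$
where $g_V$ is the product of the remaining factors that meet $V$.

**Definition 3.2.** A commuting weight is *absorbing*, with constants $K,\lambda_0,\lambda_1>0$, if the following conditions hold.

1. There are decompositions $b_x=q_x+r_x$ with $0\le r_x\le Kq_x$. All the operators $q_x,r_x$ commute with one another and with the Boltzmann factors.
2. Every connected region $V$ has a boundary weight $f_V$ such that, for every non-empty $I\subseteq V$,
$$\operatorname{Tr}_V\Big(g_V\prod_{x\in I}q_x\prod_{x\in V\setminus I}r_x\Big)=\lambda_0^{|I|}\lambda_1^{|V\setminus I|}f_V.\tag{5}$$

The operator $q_x$ plays the role of the Haar idempotent. A single occurrence of it in $V$ fixes the boundary operator up to a scalar.

### 3.2. From absorbing weights to the fixed point

Put $\theta=\lambda_1/(\lambda_0+\lambda_1)<1$.

**Proposition 3.3.** *Consider an absorbing weight and a connected region $V$. There is a boundary weight $f$ for $V$ such that*
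$$f\le\operatorname{Tr}_Vw[V]\le(1+\epsilon)f,\qquad\epsilon=K\theta^{|V|-1}.\tag{6}$$
*If $V$ is the union of two connected regions $V_1,V_2$ at distance at least two, then the same inequalities hold with $1+\epsilon=\prod_{i=1,2}(1+K\theta^{|V_i|-1})$.*

**Proof.** Let $V$ be connected and put $m=|V|$. Expanding each $b_x$ and applying (5) gives
$$\operatorname{Tr}_Vw[V]=f+\operatorname{Tr}_V\Big(g_V\prod_{x\in V}r_x\Big),\qquad f=\big((\lambda_0+\lambda_1)^m-\lambda_1^m\big)f_V.$$
The last partial trace is positive. Its factors commute, so we may bound one $r_x$ by $Kq_x$. By (5), it is then at most $K\lambda_0\lambda_1^{m-1}f_V$. Since
$$(\lambda_0+\lambda_1)^m-\lambda_1^m\ge\lambda_0(\lambda_0+\lambda_1)^{m-1},$$
this proves (6).

In the second case, no Boltzmann factor meets both regions. Hence $\operatorname{Tr}_Vw[V]=z_1z_2$, where $z_i=\operatorname{Tr}_{V_i}w[V_i]$. Let $f_i$ be the boundary weights just constructed.

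Both $z_1$ and $f_1$ act trivially on $V_2$ and commute with $w[V_2]$, so they commute with $z_2$. The same holds with the indices exchanged, and $f_1$ commutes with $f_2$. We may therefore multiply the two pairs of inequalities. The product $f_1f_2$ is a boundary weight for $V$. ∎

**Example 3.4.** For the toric code, the star factor is proportional to $1+\tanh(\beta/2)X_v$, where $X_v$ is a product of four Pauli operators. Suppose that $m$ stars meet the connected region $V$. The partial trace of their product is proportional to
$$1+\tanh(\beta/2)^m\prod_vX_v.$$
This has the form of the noisy toric code boundary state in [15, Section 3], and it flows to the maximally mixed fixed point.

## 4. The flow in the Hopf algebra case

**Lemma 4.1.** *If the edge $e$ belongs to the star $v$ and to the plaquette $p$, then*
$$\operatorname{tr}_e\mathsf S_v=\operatorname{tr}_e\mathsf P_p=n^{-1},\qquad\operatorname{tr}_e(\mathsf S_v\mathsf P_p)=n^{-2}.$$

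**Proof.** Separate the edge $e$ by writing
$$\mathsf S_v=\sum_iL_\pm^{a_i}\otimes X_i,\qquad\mathsf P_p=\sum_jT_\pm^{f_j}\otimes Y_j.$$
By the first identity in (2), applying $\hat h$ to any one leg of $\Delta^{(3)}(h)$ leaves $n^{-1}1^{\otimes3}$. Thus $\sum_i\hat h(a_i)X_i=n^{-1}$. Dually, $\sum_jf_j(h)Y_j=n^{-1}$.

By Lemma 2.4, the three partial traces are these two sums and their product. ∎

**Proposition 4.2.** *The weight of Example 2.5 is absorbing, with constants independent of $L$.*

**Proof.** Take $\mathcal Z=\mathbb C1$ and
$$b_x=(1+\gamma\mathsf S_x)(1+\gamma\mathsf P_{p_x}),\qquad q_x=1,\qquad r_x=b_x-1.$$
The first condition holds with $K=e^{2\beta}$.

Let $V$ be connected and let $x\in V$. Let $Q$ be a product of $k$ distinct star and plaquette projections meeting $V$, in which neither $\mathsf S_x$ nor $\mathsf P_{p_x}$ occurs. We claim that
$$\operatorname{tr}_VQ=n^{-k}.\tag{7}$$

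Call two edges *adjacent* if they share both a vertex and a plaquette. The two edges of a cell are adjacent, and any two neighbouring cells contain a pair of adjacent edges. We can therefore list the edges of $V$ so that the first lies in the cell $x$ and each later one is adjacent to an earlier one.

Trace out the edges in this order. We show by induction that each step replaces every remaining projection acting on the current edge by $n^{-1}$.

Two stars and two plaquettes act on any edge. When its turn comes, at least one of these stars and one of these plaquettes are absent from the product. For the first edge, this is the assumption on $Q$. For a later edge, they are the star and the plaquette that it shares with an earlier edge. Lemma 4.1 therefore applies. Every factor of $Q$ acts on some edge of $V$, so (7) follows.

Now choose $x\in I$ in (5). Since $q_x=1$, the operator inside the partial trace is a linear combination of such products $Q$. Its normalized partial trace is obtained by substituting $n^{-1}$ for every projection. Thus (5) holds with
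$$\lambda_0=1,\qquad\lambda_1=(1+\gamma/n)^2-1,$$
and with a positive scalar $f_V$ independent of $I$. ∎

## 5. The flow in the string-net case

For a leg $\ell$, let $\delta_\ell$ be the operator that multiplies by the dimension of its label. A half-edge *borders* the two corners next to it. A tail borders the corner that contains it.

**Lemma 5.1.** *Let $\ell$ be a leg at the vertex $x$.*

1. *Let $O$ be a product of label projections on the other legs and of rungs at distinct corners not bordered by $\ell$. If one of these is an $s$-rung with $s\ne\mathbf 1$, then $\operatorname{Tr}_x(\delta_\ell O)=0$.*
2. *If $O$ projects onto fixed labels of the other four legs, then $\operatorname{Tr}_x(\delta_\ell O)$ is the product of their four dimensions.*

**Proof.** Rotate the legs so that $\ell$ comes first. The summands of $\mathscr H_x$ become $\operatorname{Hom}(\bar a,Z)$, where $a$ is the object on $\ell$ and $Z$ is the tensor product of the other four objects.

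The operator $O$ acts by composition with morphisms that do not depend on $a$. By (3), $\operatorname{Tr}_x(\delta_\ell O)$ is a sum of spherical traces of endomorphisms of the objects $Z$. In the second case there is a single term, $\operatorname{tr}_{\mathcal C}\mathrm{id}_Z$, which proves the assertion.

In the first case, each endomorphism consists of parallel strands, with at most one rung between two consecutive strands. We omit a trivial tail crossed by a rung. Choose a rung with $s\ne\mathbf 1$. By sphericality, we may close the strands on its left around the left, and those on its right around the right. The resulting closed diagram is a composition $\mathbf 1\to s\to\mathbf 1$, which vanishes. ∎

**Proposition 5.2.** *The weight of Example 2.6 is absorbing, with constants independent of $L$.*

**Proof.** Let $\mathcal Z$ be generated by all label projections. For $p=p_x$, with tail $t$, put
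$$b_x=\mathsf M_p(1+\gamma\mathsf P_p),\qquad q_x=d_{\max}^{-1}\mathsf M_p\delta_t,\qquad r_x=b_x-q_x.$$
Since $1\le\delta_t\le d_{\max}$, property (a) gives the first condition with $K=e^\beta d_{\max}$.

*Step 1.* The operator inside the partial trace in (5) is a product $\prod_pu_p$ over the plaquettes meeting $V$. Each factor has the form
$$u_p=\mathsf M_p(\phi_p+c_p\mathsf P_p),$$
where $\phi_p$ is a function of the tail label and $c_p$ is a scalar.

By property (b), deleting the terms $\mathsf P_p^s$ with $s\ne\mathbf 1$ turns $u_p$ into $\mathsf M_p\bar u_p$, where
$$\bar u_p=\phi_p+c_p\kappa^{-1}\chi_p.$$
This is a function of the tail label alone. Put $\lambda(u_p)=\sum_ad_a\bar u_p(a)$, and define
$$\lambda_0=\lambda(q_x)=\frac{\kappa}{d_{\max}},\qquad\lambda_1=\lambda(r_x)=\sum_ad_a+\frac\gamma\kappa-\lambda_0>0.$$

*Step 2.* List the vertices of $V$ as $x_1,\dots,x_m$, with $x_1\in I$ and each later vertex a neighbour of an earlier one. Let $V_k=\{x_1,\dots,x_k\}$. We use the following notation.

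- $i_k$ is the number of edges with both ends in $V_k$.
- $\partial V_k$ is the set of edges with exactly one end in $V_k$. For such an edge, $\delta_e$ acts on its outer half.
- $\mathsf M^{(k)}$ is the product of the $\mathsf M_e$ over the edges that bound a plaquette meeting $V$ and have no end in $V_k$.
- $\mathcal P_k$ is the set of plaquettes meeting $V_k$ whose tail is attached outside $V_k$.
- $\mathcal Q_k$ is the set of plaquettes meeting $V$ but not $V_k$.

We claim that
$$\operatorname{Tr}_{V_k}\prod_pu_p=\kappa^{i_k-k}\prod_{j\le k}\lambda(u_{p_{x_j}})\cdot\mathsf M^{(k)}\prod_{e\in\partial V_k}\delta_e\prod_{p\in\mathcal P_k}\bar u_p\prod_{p\in\mathcal Q_k}u_p.\tag{8}$$
For $k=0$ there is nothing to prove.

Assume (8) for $k-1$, and trace out $x=x_k$. If $k=1$, let $\ell$ be the tail of $x$. Otherwise, let $\ell$ be a half-edge leading to $V_{k-1}$.

In both cases, the expression depends on the label of $\ell$ only through a factor $\delta_\ell$. Moreover, no rung occurs at a corner bordered by $\ell$. For $k=1$ this holds because $u_{p_x}=q_x$. For $k>1$ it holds because those plaquettes meet $V_{k-1}$.

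Expand the plaquettes of $\mathcal Q_{k-1}$ that contain $x$, using property (c). By Lemma 5.1(1), each of their factors $u_p$ may be replaced by $\mathsf M_p\bar u_p$. What remains on $\mathscr H_x$ is a function of the labels. By Lemma 5.1(2), summing over the label of $\ell$ produces the dimensions of the other four labels. We then sum over those.

- A half-edge $e$ leading outside $V_k$ carries $\mathsf M_e$, and leaves $\delta_e$ on the opposite half.
- Each further half-edge leading to $V_{k-1}$ already carries a factor $\delta_e$, and contributes $\sum_ad_a^2=\kappa$.
- If $k>1$, the tail carries $\bar u_{p_x}$ and contributes $\lambda(u_{p_x})$.

For $k=1$, the remaining scalar is $d_{\max}^{-1}=\kappa^{-1}\lambda(q_x)$. For $k>1$, it is $\kappa^{i_k-i_{k-1}-1}\lambda(u_{p_x})$. This proves (8).

*Step 3.* For $k=m$, the set $\mathcal Q_m$ is empty. Equation (8) becomes (5), with
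$$f_V=\kappa^{i_m-m}\,\mathsf M^{(m)}\prod_{e\in\partial V}\delta_e\prod_{p\in\mathcal P_m}\big(1+\gamma\kappa^{-1}\chi_p\big).$$
This operator does not depend on $I$. Its factors are positive elements of $\mathcal Z$, each acting on one cell or on two neighbouring cells of $V^+\setminus V$.

A plaquette that does not meet $V$ contains no edge of $\partial V$. By property (a), its Boltzmann factor commutes with all the factors of $f_V$. Hence $f_V$ is a boundary weight. ∎

## 6. A factorization theorem for the relative entropy

### 6.1. From the fixed point to block factorization

Fix a commuting weight and a regular state $\rho$, and abbreviate $D_R=D_R(\rho)$. We first replace $\sigma$ by a reference state that is thermal in a given region and agrees with $\rho$ away from it.

**Lemma 6.1.** *For every region $R$ there is a regular state $\omega=w[R]\,Y$, where $Y\ge0$ acts trivially on $R$ and commutes with all Boltzmann factors meeting $R$, such that*
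$$D_{R'}=D(\rho\|\omega)-D(\rho_{R'^c}\|\omega_{R'^c})\quad\text{for all }R'\subseteq R,\qquad D(\rho\|\omega)\le D_{R^+}.$$

**Proof.** Let $\mathcal A$ be the $*$-algebra generated by $\operatorname{End}\mathscr H_R$ and the factors meeting $R$. It acts on $R^+$. The other factors belong to its commutant $\mathcal A'$, so $\sigma=w[R]Y_0$ for some positive $Y_0\in\mathcal A'$.

Decompose
$$\mathscr H=\bigoplus_i\mathscr K_i\otimes\mathscr K_i',\qquad\mathcal A=\bigoplus_i\operatorname{End}\mathscr K_i\otimes1,\qquad w[R]=\bigoplus_iw_i\otimes1.$$
Let $\rho_i$ be the partial trace over $\mathscr K_i$ of the $i$-th diagonal block of $\rho$. It vanishes when $w_i=0$. Omitting those indices, put
$$Y=\bigoplus_i1\otimes\frac{\rho_i}{\operatorname{Tr}w_i},\qquad\omega=w[R]Y.$$
Then $\omega$ is a state that agrees with $\rho$ on $\mathcal A'$. The map $\rho\mapsto\omega$ is linear and positive, and it fixes $\sigma$. Since $\rho$ lies between two positive multiples of $\sigma$, so does $\omega$. Hence $\omega$ is regular.

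For $R'\subseteq R$, put $z=\operatorname{Tr}_{R'}w[R]$. This operator commutes with $Y$ and $Y_0$, and
$$\omega_{R'^c}=zY,\qquad\sigma_{R'^c}=zY_0.$$
Consequently,
$$D(\rho_{R'^c}\|\sigma_{R'^c})-D(\rho_{R'^c}\|\omega_{R'^c})=\operatorname{Tr}\rho(\log Y-\log Y_0)=D(\omega\|\sigma),$$
where the last equality holds because $\rho$ and $\omega$ agree on $\mathcal A'$. Subtracting this identity from its case $R'=\emptyset$ proves the first assertion.

The states $\rho$ and $\omega$ have the same marginal outside $R^+$. Data processing therefore gives
$$D(\omega\|\sigma)\ge D(\rho_{(R^+)^c}\|\sigma_{(R^+)^c}).$$
Together with $D(\rho\|\omega)=D(\rho\|\sigma)-D(\omega\|\sigma)$, this proves the second assertion. ∎

**Proposition 6.2.** *Let $R=U\sqcup V\sqcup W$, with $U$ and $W$ at distance at least two. Suppose that $f\le\operatorname{Tr}_Vw[V]\le(1+\epsilon)f$ for a boundary weight $f$ for $V$. Then*
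$$D_R+D_V\le D_{UV}+D_{VW}+2\sqrt\epsilon\,D_{R^{++}}.$$

**Proof.** Put $E=R^c$. Apply Lemma 6.1 to $R^+$, obtaining $\omega=w[R^+]Y$. For a region $X$, write $d(X)=D(\rho_X\|\omega_X)$. The lemma gives
$$D_R+D_V-D_{UV}-D_{VW}=d(UE)+d(WE)-d(UWE)-d(E).\tag{9}$$

Let $w'$ be the product of the factors that meet $R^+$ but not $V$. Then
$$\omega_{UWE}=(\operatorname{Tr}_Vw[V])\,w'Y.$$
The positive operator $w'Y$ commutes with $\operatorname{Tr}_Vw[V]$. It also commutes with the factors of $f$, by Definition 3.1 and because $Y$ acts trivially on $R^+$. Hence the operator $\zeta=(1+\epsilon)fw'Y$ satisfies
$$\zeta=\omega_{UWE}+N,\qquad0\le N\le\epsilon\,\omega_{UWE}.$$

The operator $Y$, the factors of $w'$ and the factors of $f$ all commute. None of them acts on both $U$ and $W$. We can therefore group them as $\zeta=G_1G_2$ and apply Lemma 2.2 to $\eta=\rho_{UWE}+N$.

The four resulting relative entropies have the form $D(\rho_X+N_X\|\omega_X+N_X)$, with $0\le N_X\le\epsilon\omega_X$. Lemma 2.1 then yields
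$$(1-\sqrt\epsilon)\big(d(UE)+d(WE)\big)\le d(UWE)+d(E).$$
Thus (9) is at most
$$\sqrt\epsilon\,\big(d(UE)+d(WE)\big)\le2\sqrt\epsilon\,D(\rho\|\omega)\le2\sqrt\epsilon\,D_{R^{++}},$$
where we used data processing and then Lemma 6.1. ∎

**Theorem 6.3.** *There are integers $m\ge2$ and $L_0\ge m+3$, depending only on $K$ and $\theta$, with the following property. For every absorbing weight with these constants on a torus of side $L\ge L_0$, and every regular state $\rho$,*
$$D(\rho\|\sigma)\le8\sum_RD_R(\rho),$$
*where $R$ runs over the $L^2$ translates of the $m\times m$ square.*

**Proof.** For $1\le a,b\le L$, let $F(a,b)$ be the average of $D_R$ over the $L^2$ translates of the $a\times b$ rectangle. Arguments larger than $L$ are read as $L$. The function $F$ is non-negative and non-decreasing in each variable. Put
$$M=\max_{1\le a,b\le L}\frac{F(a,b)}{ab},$$
so that $F(a,b)\le abM$ for all positive integers $a,b$. We take $m\ge2$ and $L\ge m+3$, and choose $m$ at the end.

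*Step 1.* We show that $F$ is almost concave. Let $2\le a\le L-2$, and let $R$ be an $(a+1)\times b$ rectangle. Let $U$ and $W$ be its first and last columns, which are at distance at least two on the torus. The remainder $V$ is connected and contains at least $a-1$ cells.

Apply Propositions 3.3 and 6.2, and average over translates. Using $b+4\le5b$, we obtain
$$F(a+1,b)-2F(a,b)+F(a-1,b)\le10\sqrt{K\theta^{a-2}}\,(a+5)\,bM.$$
Define
$$\tau_m=10\sqrt K\sum_{k\ge m}(k+5)\theta^{(k-2)/2}.$$
Summing the second differences from $m$ to $a$ gives
$$F(a+1,b)-F(a,b)\le F(m,b)+\tau_mbM\qquad(m\le a\le L-2).$$
Summing once more, and using monotonicity when $a\le m$, gives
$$F(a,b)\le a\big(F(m,b)+\tau_mbM\big)\qquad(1\le a\le L-1).\tag{10}$$

*Step 2.* We close the rectangle around the torus. Let $R$ be an $L\times b$ rectangle, and let $U,W$ be two of its columns at distance $\lfloor L/2\rfloor$. Then $UV$ and $VW$ are rectangles of width $L-1$.

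The region $V$ consists of two rectangles at distance two, each with at least $\lfloor L/2\rfloor-1$ cells. Put
$$\epsilon_L=\big(1+K\theta^{\lfloor L/2\rfloor-2}\big)^2-1.$$
Propositions 3.3 and 6.2 give
$$F(L,b)\le2F(L-1,b)+10\sqrt{\epsilon_L}\,LbM.$$
Let $\tau=2\tau_m+10\sqrt{\epsilon_L}$. Combining this inequality with (10), we find
$$F(a,b)\le a\big(2F(m,b)+\tau bM\big)\qquad(1\le a,b\le L).\tag{11}$$

*Step 3.* The same argument in the vertical direction gives
$$F(m,b)\le b\big(2F(m,m)+\tau mM\big).$$
Substituting into (11) and maximizing over $a,b$ yields
$$M\le4F(m,m)+(2m+1)\tau M.$$

Since $\tau_m$ decays exponentially, we can choose $m$ with $2(2m+1)\tau_m\le1/4$. Next, choose $L_0\ge m+3$ such that $10(2m+1)\sqrt{\epsilon_L}\le1/4$ for all $L\ge L_0$. Then $M\le8F(m,m)$, and
$$D(\rho\|\sigma)=F(L,L)\le L^2M\le8L^2F(m,m).$$
This is the asserted inequality. ∎

### 6.2. Applications to thermalization

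We return to Examples 2.5 and 2.6. It remains to compare $D_R$ with the entropy produced in a square of fixed size.

**Lemma 6.4.** *For every $m\ge2$ there is $\alpha_m>0$ such that, for all $L\ge m+3$, every $m\times m$ square $R$ and every regular state $\rho$,*
$$\alpha_mD_R(\rho)\le\sum_{J\text{ supported in }R}\mathrm{EP}_J(\rho).$$
*The inequality also holds for $R=\Lambda$ and any $L\ge3$, with a positive constant that may depend on $L$.*

**Proof.**

*Step 1.* Let $\mathcal L_R$ be the sum of the $\mathcal L_J$ with $J$ supported in $R$. Since the terms of $H$ commute, $\mathcal L_R$ acts only on $R^+$. It satisfies detailed balance for the faithful Gibbs state of the terms meeting $R$. For squares, it is the same generator for every position and every $L\ge m+3$. Theorem 2.8 therefore supplies a constant $\alpha_m$, with the rest of the torus as reference system.

Restrict the semigroup to $\Pi\mathscr H$, where $\sigma$ is faithful. Let $\mathcal E$ be its limit, and let $\mathcal N\subseteq\operatorname{End}(\Pi\mathscr H)$ be the commutant of its jump operators. The last term in (4) is constant along the semigroup. Differentiating the inequality of Theorem 2.8 at $t=0$ gives
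$$\alpha_m\big(D(\rho\|\sigma)-D(\rho|_{\mathcal N}\|\sigma|_{\mathcal N})\big)\le\sum_{J\text{ supported in }R}\mathrm{EP}_J(\rho).\tag{12}$$

*Step 2.* We show that $\mathcal N$ commutes with $\Pi\operatorname{End}(\mathscr H_R)\Pi$. Since $J=\sum_\nu J(\nu)$, it suffices to show that the algebra generated by the couplings in $R$ contains these operators. This is immediate for quantum doubles.

For string nets, an operator $\Pi O\Pi$ with $O\in\operatorname{End}\mathscr H_R$ preserves the labels of the edges leaving $R$. Fix those labels. The matching configurations in $R$ form a direct sum of blocks, indexed by the labels of the internal edges.

Each block is a tensor product of vertex spaces, summed over tail labels. It is non-zero, because some tail label is admissible for any four edge labels. The couplings generate the projection onto each block and all operators within it. They also connect any two blocks that differ on a single internal edge. Hence they generate the full matrix algebra for each choice of boundary labels, as required.

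*Step 3.* We realize $\mathcal N$ outside $R$, by the usual argument from operator algebra error correction [25]. The vectors $O\psi$, with $O\in\operatorname{End}\mathscr H_R$ and $\psi\in\Pi\mathscr H$, span $\mathscr H_R\otimes\operatorname{supp}\sigma_{R^c}$. For $y\in\mathcal N$, define
$$\hat y(O\psi)=Oy\psi.$$
Step 2 gives
$$\langle O\psi,O'y\psi'\rangle=\langle Oy^\dagger\psi,O'\psi'\rangle.$$
This shows that $\hat y$ is well defined and that $y\mapsto\hat y$ is a unital $*$-homomorphism.

The operator $\hat y$ extends $y$ and commutes with $\operatorname{End}\mathscr H_R$, so it acts only on $R^c$. By data processing,
$$D(\rho|_{\mathcal N}\|\sigma|_{\mathcal N})\le D(\rho_{R^c}\|\sigma_{R^c}).$$
Substitution in (12) proves the lemma for squares. The same three steps apply to $R=\Lambda$. ∎

**Theorem 6.5.** *Consider the quantum double model of a finite-dimensional $C^*$-Hopf algebra, or the string-net model with tails of a unitary fusion category. Fix $\beta\in(0,\infty)$, and fix couplings and rates as in Section 2.4. There is $\alpha>0$ such that, for every $L\ge3$, every state $\rho$ on $\Pi\mathscr H$ and every $t\ge0$,*
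$$D(e^{t\mathcal L}\rho\,\|\,\sigma)\le e^{-\alpha t}D(\rho\|\sigma).$$

**Proof.** By Propositions 4.2 and 5.2, the weight is absorbing with constants independent of $L$. Let $m$ and $L_0$ be given by Theorem 6.3.

Each coupling is supported in at most $m^2$ translates of the $m\times m$ square. For $L\ge L_0$ and regular $\rho$, Theorem 6.3 and Lemma 6.4 therefore give
$$D(\rho\|\sigma)\le8\sum_RD_R(\rho)\le\frac{8m^2}{\alpha_m}\sum_J\mathrm{EP}_J(\rho).$$
The finitely many smaller tori are covered by the case $R=\Lambda$ of Lemma 6.4. Taking the least of these constants proves the MLSI for all $L$.

Regular states remain regular under the semigroup. Grönwall's inequality gives the asserted decay for them, and continuity extends it to all states on $\Pi\mathscr H$. ∎

**Corollary 6.6.** *The spectral gap of $\mathcal L$ on $\Pi\mathscr H$ is at least $\alpha/2$. Moreover, there is a constant $c$ independent of $L$ such that every initial state satisfies*
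$$\|e^{t\mathcal L}\rho-\sigma\|_1\le cL\,e^{-\alpha t/2}.$$
*In particular, after a time $O(\log(L/\epsilon))$, any two encoded states are within trace distance $\epsilon$, so no decoder can recover the stored information.*

**Proof.** The gap bound follows by linearizing the MLSI at $\sigma$ [9]. For the second assertion, combine Pinsker's inequality with Theorem 6.5 and
$$D(\rho\|\sigma)\le\log\dim\mathscr H+\beta\|H\|=O(L^2).\qquad∎$$

**Remark 6.7.** The constant $\alpha$ depends on the temperature, and we have not optimized this dependence. For quantum doubles, the theorem applies to the full tensor product Hilbert space. For string nets, it applies to $\Pi\mathscr H$, with a bath that preserves the matching of labels.

If mismatched labels are instead given a finite energy cost, they can disconnect parts of a region from the cell carrying $q_x$. The proof of (8) then fails, and we make no claim about that variant.

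## Appendix A. Proofs of Section 2

**Proof of Lemma 2.1.** The upper bound is (1). For the lower bound, restrict to the common support and put
$$X=\rho-\omega,\qquad\rho_t=\omega+tX,\qquad\varphi(t)=D(\rho_t\|\omega).$$
Then $\varphi(0)=\varphi'(0)=0$ and $\varphi''(t)=Q(\rho_t)$, where
$$Q(Z)=\int_0^\infty\operatorname{Tr}\big[X(Z+s)^{-1}X(Z+s)^{-1}\big]\,ds.$$
The function $Q$ is non-increasing in the operator order and homogeneous of degree $-1$. Hence
$$k(t):=(1-t)\varphi''(t)=Q\Big(\omega+\frac{t}{1-t}\rho\Big)$$
is non-increasing on $[0,1)$.

Taylor's formula gives $\varphi(1)=\int_0^1k(t)\,dt$. For $0<u<1$, it also gives
$$\varphi(u)=\int_0^1\frac{(u-t)_+}{1-t}\,k(t)\,dt\ge\big(u+(1-u)\log(1-u)\big)\varphi(1),$$
where we applied Chebyshev's integral inequality to the two non-increasing factors.

Take $u=1/(1+\epsilon)$, and apply (1) with the positive operator $\epsilon\omega-N$. We obtain
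$$D(\rho+N\|\omega+N)\ge(1+\epsilon)\varphi(u)\ge\big(1-\epsilon\log(1+1/\epsilon)\big)D(\rho\|\omega).$$
The inequality $\log(1+y)\le\sqrt y$ completes the proof. ∎

**Proof of Lemma 2.2.** Put $G_1'=\operatorname{Tr}_UG_1$ and $G_2'=\operatorname{Tr}_WG_2$. Each of $G_1,G_1'$ commutes with each of $G_2,G_2'$, and
$$\zeta_{UE}=G_1G_2',\qquad\zeta_{WE}=G_1'G_2,\qquad\zeta_E=G_1'G_2'.$$
Each marginal of $\eta$ is supported within the corresponding marginal of $\zeta$. We may therefore split the four logarithms inside the traces. All terms containing $\zeta$ cancel, and the remaining inequality is strong subadditivity for $\eta$. ∎

**Proof of Lemma 2.4.** The second identity in (2) shows that every linear map $F:A\to A$ has normalized trace
$$\operatorname{tr}F=\hat h\big(S(h_{(1)})F(h_{(2)})\big).$$
Therefore
$$\operatorname{tr}(L_+^aT_+^f)=\hat h\big(a\,h_{(2)}S(h_{(1)})\big)f(h_{(3)})=\hat h(a)f(h),$$
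where we used traciality in the first equality and the antipode identity with $S^2=\mathrm{id}$ in the second. Similarly,
$$\operatorname{tr}(L_-^aT_+^f)=\hat h\big(S(h_{(1)})h_{(2)}S(a)\big)f(h_{(3)})=\hat h(a)f(h),$$
since $\hat h\circ S=\hat h$. Conjugation by $S$ exchanges $L_+$ with $L_-$ and $T_+$ with $T_-$, which gives the other two cases. ∎
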